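\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\td}{\tilde d}
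\newcommand{\tn}{\tilde\nabla}
\newcommand{\tRm}{\widetilde{\Rm}}
\newcommand{\KC}{K^{\mathbb C}}

\title[Strong Uniqueness of the Ricci Flow]{Strong Uniqueness of the Ricci Flow under Nonnegative Complex Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g_0)$ be a complete Riemannian manifold with nonnegative complex sectional curvature. We prove that only one complete Ricci flow starts from $g_0$. No upper curvature bound and no noncollapsing condition is imposed on $g_0$ or on the flow. This settles the uniqueness problem for the flow of Cabezas-Rivas and Wilking in every dimension.

The proof rests on a general criterion. A complete Ricci flow has no complete competitor if its curvature scale and injectivity radius at distance $d$ from a base point are at least $\sqrt t\,\phi(d)$, where $\phi$ is nonincreasing and not integrable.

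As a corollary, Chen's strong uniqueness theorem for nonnegatively curved three-manifolds holds without a curvature bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}
On a closed manifold, the Ricci flow $\partial_tg=-2\Ric$ is determined by its initial metric \cite{Ha1}. On a complete noncompact manifold, Chen-Zhu \cite{CZ} proved uniqueness among flows of bounded curvature, which is the class of Shi's solutions \cite{Shi}. Kotschwar \cite{Ko2} allowed quadratic curvature growth for flows uniformly equivalent to their initial metric, and Lee \cite{Le} allowed $|\Rm|\leq C/t$. Flower-Lee-Schulze \cite{FLS} treated singular initial data for nonnegatively curved flows with scaling invariant curvature bounds. In these results both flows obey a curvature bound.

One speaks of \emph{strong} uniqueness when the competing flow is only assumed to be complete. Chen \cite{Ch} proved it for three-manifolds of bounded nonnegative sectional curvature, Topping \cite{To2} for all surfaces, and Lee \cite{Le} for uniformly noncollapsed three-manifolds with $\Ric\geq0$. Recently, Huang-Peng \cite{HP1} obtained strong uniqueness results in all dimensions, for flat initial metrics and under a lower Ricci bound together with a uniform lower bound on the injectivity radius. In \cite{HP2} they extended Perelman's pseudolocality theorem to all complete flows.

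Cabezas-Rivas and Wilking \cite{CW} constructed a Ricci flow from every complete metric with nonnegative complex sectional curvature, written $\KC\geq0$. This condition follows from nonnegativity of the curvature operator, and in dimension three it means nonnegative sectional curvature. Topping's ICM address \cite[Section 4]{To1} poses the uniqueness of this flow as an open question. The theorems above do not answer it, since the initial metric may collapse at infinity and the flow may have unbounded curvature at every time \cite[Theorem 4]{CW}.

We answer the question in the strong form, following the plan of Klemmensen's work on Calabi-Yau cones \cite{Kl}. There, a monotone entropy is built from the heat kernel of the unknown metric and is shown to have the same value at both ends, which gives a Liouville theorem. A blowup argument then gives a H\"older-type estimate for the distance from the unknown metric to a model. Here the unknown is an arbitrary complete Ricci flow, and the model is a reference flow whose geometry degenerates at infinity at a controlled rate.

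\subsection{Structure of the Paper}
The main result is the following.

\begin{mtheorem}[Theorem \ref{Main}]\label{A}
Let $(M^n,g_0)$ be complete with $\KC\geq0$. Any two complete Ricci flows on $M\times[0,T]$ with initial metric $g_0$ are equal, and they have $\KC\geq0$ at every time.
\end{mtheorem}

It is deduced from a criterion with no sign condition on the curvature. Call $\phi\colon[0,\infty)\to(0,\infty)$ \emph{admissible} if it is nonincreasing and $\int_0^\infty\phi=\infty$. This is the analogue of T\"acklind's condition for the heat equation \cite{Tk}.

\begin{mtheorem}[Theorem \ref{Criterion}]\label{B}
Let $\tg(t)$, $t\in[0,T]$, be a complete Ricci flow, let $o\in M$, and let $\phi$ be admissible. Suppose that for all $x\in M$ and $t>0$,
\[
|\tRm|(x,t)\leq\frac1{t\,\phi(\td_t(o,x))^2},\qquad \inj_{\tg(t)}(x)\geq\sqrt t\,\phi(\td_t(o,x)).
\]
Then every complete Ricci flow on $M\times[0,T]$ with initial metric $\tg(0)$ equals $\tg$.
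\end{mtheorem}

Section \ref{SecLiouville} proves a Liouville theorem by squeezing Perelman's entropy, and derives a local curvature estimate from it by blowup. This estimate is a case of the pseudolocality theorem of Huang-Peng \cite{HP2}, and no novelty is claimed for the conclusions of that section. We include a proof to keep the paper self-contained. It follows Perelman \cite[Sections 9 and 10]{Pe} and Wang \cite{Wa}, with the monotonicity justified through a forward evolution equation. That equation is a weighted form of the evolution of the weighted scalar curvature, for which see Streets \cite{St}.

Section \ref{SecEstimate} proves a H\"older-type estimate for the difference of two flows. It uses Kotschwar's PDE-ODE system \cite{Ko1}, prolonged by one more derivative so that the classical maximum principle applies. The estimate shows that a discrepancy between the flows travels with speed at most $C/r$ where the reference flow is regular at scale $r$. For admissible $\phi$, it therefore cannot arrive from infinity in finite time. The use of a shrinking domain is inspired by \cite{ST,Le}.

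Section \ref{SecNonneg} verifies the criterion for the flow of \cite{CW}, with $\phi(d)=c/(1+d)$. The curvature bound comes from the Harnack inequality, used as in \cite[Section 7.2]{Pe}, and the injectivity radius bound comes from Sharafutdinov's retraction \cite{Sha}. The Harnack inequality plays a similar role in the uniqueness theorem of Daskalopoulos-S\'aez \cite{DS} for the mean curvature flow of convex graphs. We finish with two consequences.

\begin{mcor}[Corollary \ref{Cor}]\
\begin{enumerate}
\item A complete three-manifold with nonnegative sectional curvature, or a complete manifold with nonnegative curvature operator, has at most one complete Ricci flow on any interval $[0,T]$.
\item Let $g_0$ be complete with bounded curvature and $\inj_{g_0}(x)\geq\phi(d_{g_0}(o,x))$ for an admissible $\phi$. Then every complete Ricci flow from $g_0$ agrees with Shi's solution for as long as both exist.
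\end{enumerate}
\end{mcor}

\section{A Liouville Theorem for Complete Ricci Flows}\label{SecLiouville}

This section shows that a complete Ricci flow cannot quickly develop large curvature in a region that is initially almost Euclidean.

\begin{definition}\
\begin{itemize}
\item Manifolds are connected, without boundary, and of dimension $n\geq2$. A Ricci flow is smooth on $M\times[0,T]$. It is \emph{complete} if every $g(t)$ is complete.
\item For $\tau>0$ put $c_\tau=n+\frac n2\log(4\pi\tau)$, and for $w\in C_c^\infty(M)$ put
\[
\E(w,g,\tau)=\int_M\Big(\tau\big(4|\nabla w|^2+Rw^2\big)-w^2\log w^2-c_\tau w^2\Big).
\]
For open $\Omega\subset M$, let $\mu(\Omega,g,\tau)$ be the infimum of $\E$ over $w\in C_c^\infty(\Omega)$ with $\int w^2=1$.
\end{itemize}
\end{definition}

\begin{notation}
We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. Integrals, distances $d_t$ and balls $B_t$ refer to $g(t)$. The ball of radius $a$ about $0$ in $(\mathbb R^n,g_E)$ is $\B_a$, and $\B=\B_1$. The constants $c,C>0$ may change from line to line.
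\end{notation}

\begin{theorem}[Liouville Theorem]\label{Liouville}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow with scalar curvature bounded below. If $\mu(M,g(0),\tau)\geq0$ for all $\tau\in(0,T]$, then every $g(t)$ is flat.
\end{theorem}

\subsection{Monotonicity of a Weighted Entropy}
In this subsection $g(t)$ is complete and $R\geq-K$ for some $K\geq0$. Constants may depend on all the data. Put $N=R+K+1\geq1$, so that
\[
\Box N=2|\Ric|^2,\qquad N\leq C(1+|\Ric|).
\]
Given $h_0\geq0$ and $w\not\equiv0$ in $C_c^\infty(M)$, let $h$ and $u$ be the solutions of
\[
\Box h=0,\quad h(0)=h_0,\qquad\qquad\Box^*u=0,\quad u(T)=w^2,
\]
constructed in Appendix \ref{AppHeat}. Fix $\tau_1>0$ and let $\tau=\tau_1+T-t$. Define
\[
\W_h(t)=\int_M\Big(\tau\Big(h\frac{|\nabla u|^2}u+hRu-2u\Delta h\Big)-hu\log u-c_\tau hu\Big).
\]
At $t=T$ we read $|\nabla u|^2/u$ as $4|\nabla w|^2$, and $\sqrt u$ as $w$. Suppose that $h(t)=\eta^2$ with $\eta$ smooth, and that $\eta$ or $u(t)$ has compact support. Integration by parts gives
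\begin{equation}\label{WE}
\W_h(t)=\E(\eta\sqrt u,g(t),\tau)-4\tau\int|\nabla\eta|^2u+\int uh\log h.
\end{equation}

\begin{prop}\label{Monotone}
$\W_h(0)\leq\W_h(T)$.
\end{prop}

\begin{proof}
We prove the inequality with $h$ replaced by $h+a$ for a constant $a>0$, and keep the name $h$. The proof also shows that all terms are finite. As $\W_h$ is linear in $h$, the proposition follows by letting $a\to0$.

\textbf{Step 1: An auxiliary one-form.} Fix $s<T$ and a compactly supported one-form $Y_s$. We solve
\[
\partial_tY=\Delta Y-\Ric(Y)+Z,\qquad Z=2\tau\Ric(dh)-dh,\qquad Y(s)=Y_s,
\]
as follows. On the domains $\Omega_j$ of Appendix \ref{AppHeat}, solve with zero boundary values and source $\zeta_jZ$. Since $|\nabla h|$ is bounded by Lemma \ref{HeatBounds}, these solutions satisfy $\Box|Y|^2\leq|Y|^2+C(1+|\Ric|^2)$. The maximum principle gives $e^{-t}|Y|^2\leq C(N+t)$, uniformly in $j$. By local parabolic estimates, a subsequence converges to a smooth solution on $M\times[s,T]$ with $|Y|^2\leq CN$.

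Put $X=Y/h$. We have $\Box\Delta h=2\langle\Ric,\nabla^2h\rangle$ and $2\dv\Ric=dR$, and the Hodge Laplacian commutes with the divergence. Hence
\begin{align*}
\Box(hR-2\Delta h)&=2h|\Ric|^2-4\dv(\Ric(dh)),\\
\Box\dv Y&=2\langle\Ric,\nabla Y\rangle+\dv Z,\\
\Box(h|X|^2)&=2\langle Z,X\rangle-2h|\nabla X|^2.
\end{align*}
Define
\[
Q=\tau^2(hR-2\Delta h)+2\tau\dv Y-h|X|^2.
\]
Using $\nabla Y=h\nabla X+dh\otimes X$ and the definition of $Z$, we obtain
\begin{equation}\label{BoxQ}
\Box Q=2h\Big|\tau\Ric+\nabla X-\frac g2\Big|^2+2\tau\Delta h-\frac n2h.
\end{equation}

\textbf{Step 2: A lower bound.} Fix $\eps>0$. By \eqref{BoxQ}, Lemma \ref{HeatBounds} and $h\geq a$,
\[
\Box(Q+\eps N)\geq c\big(|\nabla X|^2+|\Ric|^2\big)-C,\qquad|Q+\eps N|\leq C\big(1+|\nabla X|+|\Ric|\big).
\]
Thus $\Box(Q+\eps N)\geq c(Q+\eps N)^2-C$. At time $s$, the function $Q+\eps N$ is bounded below by Lemma \ref{HeatBounds}. By Lemma \ref{MaxPrinciple}(a), it is bounded below on $M\times[s,T]$.

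\textbf{Step 3: The Fisher information.} Set
\[
m=\int hu,\qquad I=\int h\Big(\frac{|\nabla u|^2}u+Ru\Big),\qquad P=\int u\Delta h,\qquad J=I-2P.
\]
The number $m$ is constant in time. By \eqref{NL1} and Lemma \ref{HeatBounds}, $P$ is bounded. Apply Lemma \ref{Duality}(a) to $Q+\eps N$ plus a large constant, use that $\int u$ is constant, and let $\eps\to0$. This gives
\[
\int Qu\Big|_{t=s}\leq\int Qu\Big|_{t=T}+\int_s^T\Big(\frac n2m-2\tau P\Big)dt.
\]
At time $T$ we integrate by parts. Since
\[
-4\tau w\langle Y,dw\rangle-\frac{w^2|Y|^2}h\leq4\tau^2h|\nabla w|^2,
\]
the first term on the right is at most $\tau_1^2J(T)$. At time $s$ we choose $Y_s=-\zeta_j\tau h\,d\log u$, for which
\[
\int\big(2\tau\dv Y-h|X|^2\big)u=\tau^2\int(2\zeta_j-\zeta_j^2)\,h\frac{|\nabla u|^2}u.
\]
Letting $j\to\infty$ gives
\begin{equation}\label{Fisher}
\tau(s)^2J(s)\leq\Theta(s):=\tau_1^2J(T)+\int_s^T\Big(\frac n2m-2\tau P\Big)dt.
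\end{equation}
In particular $I$ is bounded.

\textbf{Step 4: The entropy.} The function $F=u\log(1+u/\eps)\geq0$ satisfies
\[
-\Box^*F=\frac{u+2\eps}{(u+\eps)^2}|\nabla u|^2+\frac{Ru^2}{u+\eps}\leq\frac{|\nabla u|^2}u+\frac{Ru^2}{u+\eps}.
\]
The right side is integrable by Step 3. Apply Lemma \ref{Duality}(b), cancel the constant $m\log\eps$, and let $\eps\to0$. We obtain $\big[\int hu\log u\big]_0^T\leq\int_0^TI\,dt$. Since $\W_h=\tau J-\int hu\log u-c_\tau m$ and $I=J+2P$, \eqref{Fisher} yields
\[
\W_h(T)-\W_h(0)\geq\Big[\frac\Theta\tau\Big]_0^T-\int_0^T\Big(\frac\Theta{\tau^2}+2P-\frac{nm}{2\tau}\Big)dt.
\]
The integrand is $(\Theta/\tau)'$, so the right side vanishes.
\end{proof}

\subsection{Proof of the Liouville Theorem}
The short-time limit of the heat kernel bounds the entropy above by zero, and the hypothesis bounds it below by zero.

\begin{proof}[Proof of Theorem \ref{Liouville}]
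Fix $x\in M$ and $b\in(0,T]$. Let $\zeta$ be a cutoff function, equal to $1$ near $x$ and supported in a normal ball of $g(b)$ about $x$. Put
\[
w_\sigma=\zeta\,(4\pi\sigma)^{-n/4}e^{-d_b(x,\cdot)^2/8\sigma},
\]
and let $u_\sigma$ be the conjugate heat solution with $u_\sigma(b)=w_\sigma^2$. Its mass tends to $1$ as $\sigma\to0$. By local parabolic estimates, a subsequence converges in $C^\infty_{\rm loc}(M\times[0,b))$ to a solution $u\geq0$ with $\int u\leq1$.

Let $h$ start at a time $t<b$ from a nonzero function $h_0\geq0$ in $C_c^\infty(M)$. Then $\int h_0u(t)=\lim\int hw_\sigma^2=h(x,b)>0$, so $u>0$ by the strong maximum principle. With $\tau=b-t$, write
\[
u=(4\pi\tau)^{-n/2}e^{-f},\qquad v=\big(\tau(2\Delta f-|\nabla f|^2+R)+f-n\big)u.
\]
Apply Proposition \ref{Monotone} to $u_\sigma$ on $[t,b]$ with $\tau_1=\sigma$. As $\sigma\to0$, $\W_h(t)$ tends to $\int h_0v$. Rescaling normal coordinates by $\sqrt\sigma$ shows that
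\[
\W_h(b)\to h(x,b)\int_{\mathbb R^n}\Big(\frac{|y|^2}2-n\Big)(4\pi)^{-n/2}e^{-|y|^2/4}\,dy=0.
\]
Hence $v\leq0$ on $M\times[0,b)$.

Now let $t=0$ and $h_0=\eta^2$, where $0\leq\eta\leq1$. Since $m=\int\eta^2u\leq1$, the hypothesis gives $\E(\eta\sqrt u,g(0),b)\geq-m\log m\geq0$. By \eqref{WE},
\[
\int\eta^2v\geq-4b\int|\nabla\eta|^2u+\int u\,\eta^2\log\eta^2.
\]
By completeness we can let $\eta\to1$ locally uniformly with $\sup|\nabla\eta|\to0$. The right side then tends to zero, so $v(\cdot,0)=0$. Perelman's pointwise identity \cite[Proposition 9.1]{Pe} reads
\[
\Box^*v=-2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u.
\]
The strong maximum principle gives $v\equiv0$, and therefore $\Ric+\nabla^2f=g/2(b-t)$ on $M\times[0,b)$.

Given $t<T$, subtract these equations for two different $b\in(t,T]$. The result is a function on the complete manifold $(M,g(t))$ whose Hessian is a positive constant multiple of the metric. Such a manifold is Euclidean \cite{Ta}. The case $t=T$ follows by continuity.
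\end{proof}

\subsection{From the Liouville Theorem to a Curvature Estimate}

\begin{prop}\label{Curvature}
There are $\delta=\delta(n)\in(0,\frac12)$ and $C_0=C_0(n)$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow with $T\leq\delta$. Suppose that in a coordinate ball $\overline\B\subset M$,
\[
|g(0)-g_E|+|\partial g(0)|+|\Rm(g(0))|<\delta.
\]
Then $|\Rm|\leq C_0$ on $\B_{1/8}\times[0,T]$.
\end{prop}

\begin{proof}
Every complete flow has $R\geq-n/2t$ \cite[Corollary 2.3]{Ch}. The hypothesis is an open condition, so by starting at an arbitrarily small positive time we may assume that $R$ is bounded below. Constants now depend only on $n$. Let $o$ be the center of $\B$.

We claim that $t|\Rm|<1$ on $\{d_t(o,\cdot)\leq\frac12\}$ if $\delta$ is small. Otherwise there are counterexamples with $\delta\to0$. In each of them, decrease $T$ to the first time at which the claim fails. Then $|\Rm|\leq1/t$ on $B_t(o,\frac12)$, and $|\Rm|(x_1,T)\geq1/T$ at a point with $d_T(o,x_1)\leq\frac12$.

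\textbf{Step 1: Entropy at time zero.} Let $w\in C_c^\infty(\B)$ have $\int w^2=1$, and put $\hat w=(\det g(0))^{1/4}w$. Then $\int\hat w^2dy=1$, and
\[
\int|\nabla w|^2\geq(1-C\delta)\int|\partial\hat w|^2dy-C\delta,\qquad\int w^2\log w^2\leq\int\hat w^2\log\hat w^2dy+C\delta.
\]
The Euclidean logarithmic Sobolev inequality \cite{Gr} says $\mu(\mathbb R^n,g_E,\tau)\geq0$ for all $\tau$. Applied with $(1-C\delta)\tau$, it gives $\mu(\B,g(0),\tau)\geq-C\delta$ for $\tau\leq1$.

\textbf{Step 2: Entropy at later times.} Choose $\eta\in C_c^\infty(\B)$ with $0\leq\eta\leq1$, $|\nabla\eta|\leq C$ and $\eta=1$ on $B_0(o,\frac78)$. Let $h$ start from $\eta^2$. Let $\psi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac34]$ and to $0$ on $[\frac78,\infty)$. Lemma \ref{Distance}(b) with $\rho=\sqrt t$ gives
\[
\Box\,\psi\big(d_t(o,\cdot)+4n\sqrt t\big)\leq C
\]
in the barrier sense. By the maximum principle, $1\geq h\geq1-C\delta$ on $B_t(o,\frac23)$.

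Let $\omega\in C_c^\infty(B_t(o,\frac23))$ have $\int\omega^2=1$, and let $\tau\leq T$. Apply Proposition \ref{Monotone} on $[0,t]$ with $w=\omega/\sqrt h$ and $\tau_1=\tau$. Then $\int hu=1$ and $\int u\leq1+C\delta$. Using \eqref{WE} at both ends, together with $h-1\leq h\log h\leq0$, we get
\[
\E(\omega,g(t),\tau)\geq\W_h(t)\geq\W_h(0)\geq\mu(\B,g(0),\tau+t)-C\delta.
\]
Therefore
\begin{equation}\label{LocalMu}
\mu\big(B_t(o,\tfrac23),g(t),\tau\big)\geq-C\delta\qquad\text{for }t\leq T\text{ and }0<\tau\leq T.
\end{equation}

\textbf{Step 3: Picking a point.} Put $\Lambda=\delta^{-1/4}$ and start with $(\bar x,\bar t)=(x_1,T)$. Write $q=|\Rm|(\bar x,\bar t)$. If the set
\[
\mathcal R=\big\{(x,t):\bar t/2\leq t\leq\bar t,\ d_t(o,x)\leq d_{\bar t}(o,\bar x)+\Lambda q^{-1/2}\big\}
\]
contains a point with $|\Rm|>4q$, make it the new $(\bar x,\bar t)$ and repeat. At each step $q\bar t$ increases, and all the sets $\mathcal R$ lie in $\{d_t\leq\frac12+2\delta^{1/4}\}$. This set is compact, so the process stops. At the end, $q\bar t\geq1$ and $|\Rm|\leq4q$ on $\mathcal R$.

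By Lemma \ref{Distance}(c), $\partial_td_t(o,x)\geq-8n\sqrt q$ as long as $d_t(o,x)\leq d_{\bar t}(o,\bar x)+(\Lambda-1)q^{-1/2}$ and $\bar t/2\leq t\leq\bar t$. For small $\delta$ it follows that
\[
B_{\bar t}\big(\bar x,\tfrac12\Lambda q^{-1/2}\big)\times\big[\bar t-\tfrac1{2q},\bar t\big]\subset\mathcal R\subset\{d_t<\tfrac23\}.
\]

\textbf{Step 4: Blowing up.} Consider the flows $q\,g(\bar t+t/q)$ for $t\in[-\frac12,0]$. On balls of radius $\Lambda/2\to\infty$ they have $|\Rm|\leq4$, and by \eqref{LocalMu} they have $\mu\geq-C\delta$ for $\tau\leq1$. Test this at $t=0$, $\tau=1$, with a normalized cutoff function of the unit ball. Volume comparison and Jensen's inequality give $-C\delta\leq C+\log\Vol B(\bar x,1)$. So the injectivity radius at $\bar x$ is bounded below \cite{CGT}.

Hamilton's compactness theorem \cite{Ha2} gives a complete limit flow of bounded curvature on $[-\frac14,0]$. It has $|\Rm|=1$ at its base point at time $0$, and $\mu\geq0$ for all $\tau\leq1$ at time $-\frac14$. This contradicts Theorem \ref{Liouville} and proves the claim.

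\textbf{Step 5: Conclusion.} We use \cite[Theorem 3.1]{Ch}: if $|\Rm|\leq r_0^{-2}$ on $B_0(o,r_0)$ at time $0$, and $|\Rm|\leq1/t$ on the precompact balls $B_t(o,r_0)$, then $|\Rm|(x,t)\leq C(r_0-d_t(o,x))^{-2}$ on these balls. With $r_0=\frac12$ we get $|\Rm|\leq C_0$ on $B_t(o,\frac14)$. While $\B_{1/8}\subset B_t(o,\frac14)$, the metric on $\B_{1/8}$ changes by a factor of at most $e^{C\delta}$. For small $\delta$ the inclusion therefore persists up to time $T$.
\end{proof}

\section{H\"older-Type Estimate for the Difference of Two Flows}\label{SecEstimate}

Throughout this section $g(t)$ and $\tg(t)$ are complete Ricci flows on $M$. Objects belonging to $\tg$ carry a tilde, and $\Box$ is the heat operator of $g$. Constants depend only on $n$ unless stated otherwise.

\subsection{The Distance to the Reference Flow}

\begin{definition}
Regard curvature tensors as $(1,3)$-tensors, and put
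\[
H=g-\tg,\qquad A=\nabla-\tn,\qquad S_k=\nabla^k\Rm-\tn^k\tRm.
\]
With norms taken in $\tg(t)$, the distance between the flows at scale $r$ is
\[
\D_r=|H|+r|A|+r^2|\tn A|+\sum_{k=0}^2r^{k+2}|S_k|.
\]
\end{definition}

\begin{definition}
The flow $\tg$ is \emph{regular at scale $r$ about $x$} on a time interval if there is a coordinate ball $\overline\B$ centered at $x$ in which the metrics $\hat g=r^{-2}\tg(t)$, for $t$ in that interval, satisfy
\[
|\hat g-g_E|+|\partial\hat g|+\sum_{k=0}^4|\hat\nabla^k\Rm(\hat g)|\leq\eps_0.
\]
Here $\eps_0=\eps_0(n)\leq\frac1{10}$ is fixed so small that this condition and $\D_r\leq\eps_0$ together imply the coordinate hypothesis of Proposition \ref{Curvature} for $r^{-2}g(t)$.
\end{definition}

\subsection{The Local Estimate}

\begin{prop}\label{Holder}
There is $C_1=C_1(n)$ with the following property. Suppose that $\tg$ is regular at scale $r$ about $x$ on $[t_0,t_1]$, where $t_1-t_0\leq sr^2$ and $s\leq\delta$. Suppose that $\D_r(\cdot,t_0)\leq\eps_0$ on $\overline\B$. Let $\M$ be the maximum of $\D_r$ on $\overline\B_{1/20}\times[t_0,t_1]$. Then
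\[
\M\leq C_1\qquad\text{and}\qquad\D_r(x,t_1)\leq C_1\sup_{\B}\D_r(\cdot,t_0)+C_1\sqrt s\,\M.
\]
\end{prop}

\begin{proof}
By scaling, let $r=1$ and $t_0=0$, and write $\D=\D_1$. Proposition \ref{Curvature} gives $|\Rm|\leq C_0$ on $\B_{1/8}\times[0,t_1]$, so $g$ and $\tg$ are uniformly equivalent there. At time $0$, the tensors $\nabla\Rm$ and $\nabla^2\Rm$ are bounded on $\B$. Shi's local estimates hold up to the initial time for those derivatives that are initially bounded \cite[Theorem 3.29]{MT}. Hence
\[
|\nabla^k\Rm|\leq C\quad(k\leq2)\qquad\text{on }\mathcal P=\overline\B_{1/20}\times[0,t_1].
\]

Let $\dot\Gamma$ be the time derivative of the Levi-Civita connection of $g$. It is a universal contraction of $g^{-1}\otimes\nabla\Rm$. We have
\begin{gather*}
\partial_tH=-2(\Ric-\widetilde{\Ric}),\qquad\partial_tA=\dot\Gamma-\dot{\tilde\Gamma},\\
\partial_t\tn A=\big(\nabla\dot\Gamma-\tn\dot{\tilde\Gamma}\big)+A*\dot\Gamma+A*\dot{\tilde\Gamma}.
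\end{gather*}
Integrating these equations in turn bounds $H$, $A$ and $\tn A$ on $\mathcal P$. This proves $\M\leq C$. The same equations show that
\begin{equation}\label{ODE}
|\partial_tH|+|\partial_tA|+|\partial_t\tn A|\leq C\D\qquad\text{on }\mathcal P.
\end{equation}

Next, $\Box\nabla^k\Rm$ is a universal polynomial in $g$, $g^{-1}$ and $\nabla^i\Rm$ with $i\leq k$. The same polynomial occurs for $\tg$, and for $k\leq2$ its two values differ by at most $C\D$. For $V=\tn^k\tRm$ we also have
\[
(\Delta-\tilde\Delta)V=(g^{-1}-\tg^{-1})*\tn^2V+g^{-1}*\big(A*\tn V+\tn A*V+A*A*V\big).
\]
This is bounded by $C\D$, since four derivatives of $\tRm$ are bounded. Therefore
\begin{equation}\label{PDE}
|\Box S_k|\leq C\D\quad(k\leq2)\qquad\text{on }\mathcal P.
\end{equation}

Put $\alpha=|H|^2+|A|^2+|\tn A|^2$ and $\gamma=\sum_{k\leq2}|S_k|_g^2$. Then $\alpha+\gamma$ is comparable to $\D^2$. By \eqref{ODE}, $\partial_t\alpha\leq C\M^2$, so $\alpha(x,t_1)\leq\alpha(x,0)+Cs\M^2$.

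By \eqref{PDE}, $\Box\gamma\leq C\M^2$. The Christoffel symbols of $g$ in the coordinates $y$ are bounded on $\mathcal P$, so $\big|\Delta|y|^2\big|\leq C$. For suitable $C'$ and $C''$, the function
\[
\gamma-C'\M^2|y|^2-C''\M^2t
\]
is thus a subsolution that is nonpositive where $|y|=\frac1{20}$. The maximum principle gives $\gamma(x,t_1)\leq\sup_\B\gamma(\cdot,0)+C''s\M^2$. Adding the two estimates and taking square roots finishes the proof.
\end{proof}

\subsection{The Uniqueness Criterion and Proof}

\subsubsection{Statement of the Criterion}

\begin{theorem}\label{Criterion}
Let $g(t)$ and $\tg(t)$, $t\in[0,T]$, be complete Ricci flows with $g(0)=\tg(0)$. Let $o\in M$ and let $\phi$ be admissible. Suppose that for all $x\in M$ and $t>0$,
\begin{equation}\label{Hyp}
|\tRm|(x,t)\leq\frac1{t\,\phi(\td_t(o,x))^2},\qquad\inj_{\tg(t)}(x)\geq\sqrt t\,\phi(\td_t(o,x)).
\end{equation}
Then $g=\tg$.
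\end{theorem}

\subsubsection{Choosing the Constants and the Weight}
Put $c_0=8n+2$ and $C_2=\max\{C_1,4\}e^{c_0}$. Choose first $s\leq\delta$ and then $\beta$ so that
\begin{equation}\label{Constants}
\beta s\geq c_0+2,\qquad C_1\big(4\eps_0e^{c_0-\beta s}+C_2\sqrt s\big)<\eps_0.
\end{equation}
Let $\kappa=\kappa(n)\leq\frac12$ be the constant of Lemma \ref{Regular} below.

Replacing $\phi(\ell)$ by a small multiple of $\int_\ell^{\ell+1}\phi$ preserves admissibility and \eqref{Hyp}. We may therefore assume that $\phi$ is Lipschitz, with
\[
\sqrt{T+1}\,\phi\leq1,\qquad2\beta\sqrt{T+1}\,|\phi'|\leq1.
\]
For large $L_0$ and small $t_*\in(0,1)$, define $L(t)$ and $r(t)$ on $[0,T]$ by
\begin{gather*}
\int_{L(t)}^{L_0}\phi(\ell+2)\,d\ell=\frac{2\beta}\kappa\big(\sqrt{t+t_*}-\sqrt{t_*}\big),\\
r(t)=\kappa\sqrt{t+t_*}\,\phi(L(t)+2).
\end{gather*}
Since $\int_0^\infty\phi=\infty$, the function $L$ is defined and positive when $L_0$ is large, and
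\begin{equation}\label{Escape}
L(T)\to\infty\quad\text{as }L_0\to\infty,\text{ uniformly in }t_*.
\end{equation}
Differentiating gives $L'=-\beta/r$. Also $r\leq1$, and almost everywhere
\begin{equation}\label{Slow}
0\leq(r^2)'=\kappa^2\phi^2+2\kappa\beta\sqrt{t+t_*}\,|\phi'|\leq1.
\end{equation}
The weight will be $e^{-\lambda}$, where
\[
\lambda(x,t)=\frac{L(t)-\td_t(o,x)}{r(t)}.
\]
By Lemma \ref{Distance}(a), $\lambda$ is continuous and $\{\lambda\geq0\}$ is compact.

\begin{lemma}\label{Regular}
Let $\kappa=\kappa(n)$ be small, and let $t_*$ be small depending on $L_0$ and $\tg$. If $\lambda(x,t_1)\geq0$ and $r=r(t_1)$, then $\tg$ is regular at scale $r$ about $x$ on $[t_1-r^2,t_1]\cap[0,T]$.
\end{lemma}

\begin{proof}
If $t_1\leq t_*$, then $r\leq\sqrt{2t_*}$, and $(x,t_1)$ lies in the compact set $\{\td_t(o,\cdot)\leq L_0\}$. For small $t_*$ the assertion follows from the smoothness of $\tg$.

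Let $t_1>t_*$, and put $\sigma=\sqrt{t_1/2}\,\phi(L(t_1)+2)$. Then $\sigma\leq1$, $\sigma^2\leq t_1/2$ and $r\leq2\kappa\sigma$. By \eqref{Hyp}, $\inj_{\tg(t_1)}(x)\geq\sigma$, and
\[
|\tRm|(y,t)\leq\sigma^{-2}\qquad\text{if }t\geq t_1/2\text{ and }\td_t(o,y)\leq L(t_1)+2.
\]
For such $t$, Lemma \ref{Distance}(c) gives $\partial_t\td_t(o,y)\geq-4n/\sigma$ as long as $\td_t(o,y)\leq L(t_1)+1$. Integrating backwards from $t_1$, we see that the curvature bound holds on
\[
\tilde B_{t_1}(x,\sigma/2)\times\big[t_1-\sigma^2/10n,\ t_1\big].
\]
Shi's local estimates \cite{Shi} give $|\tn^k\tRm|\leq C\sigma^{-2-k}$ for $k\leq4$ on a parabolic neighborhood of $(x,t_1)$ of size $c\sigma$.

Take normal coordinates of $\tg(t_1)$ at $x$, rescaled by $r$. The sum in the definition of regularity is at most $C\kappa^2$ at time $t_1$. Integrating the evolution of the metric and its Christoffel symbols gives the same bound on $[t_1-r^2,t_1]$. It remains to take $C\kappa^2\leq\eps_0$.
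\end{proof}

\subsubsection{Setting up the Contradiction}
We prove the following claim.

\medskip
\textbf{Claim:} $\D_{r(t)}(x,t)<\eps_0e^{-\lambda(x,t)}$ on $\{\lambda\geq0\}$.
\medskip

The Claim implies the theorem. Indeed, for fixed $(x,t)$ and large $L_0$ it gives
\[
|g-\tg|(x,t)\leq\exp\big(\td_t(o,x)-L(T)\big),
\]
and the right side tends to zero by \eqref{Escape}.

Suppose that the Claim is false. The set where it fails is compact and does not meet $\{t=0\}$, where $\D_r=0$. Choose a point $(x,t_1)$ of this set with $t_1$ minimal, and put
\[
r=r(t_1),\qquad\lambda_1=\lambda(x,t_1)\geq0,\qquad t_0=\max\{0,t_1-sr^2\}.
\]
Lemma \ref{Regular} applies both at $(x,t_1)$ and at $(o,t_1)$. Hence, for $t\in[t_0,t_1]$, we have $|\tRm|\leq r^{-2}$ on $\tilde B_t(o,r/2)\cup\tilde B_t(x,r/2)$. Lemma \ref{Distance}(c) gives $\partial_t\td_t(o,x)\geq-8n/r$. So every $y$ in the coordinate ball $\overline\B$ about $x$ satisfies
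\[
\td_t(o,y)\leq\td_t(o,x)+2r\leq\td_{t_1}(o,x)+c_0r.
\]
Since $r(t)\leq r$, we also have $L(t)\geq L(t_1)+\beta(t_1-t)/r$. Therefore
\[
L(t)-\td_t(o,y)\geq r\,\nu(t),\qquad\text{where }\nu(t)=\lambda_1-c_0+\frac{\beta(t_1-t)}{r^2}.
\]
If $\nu(t)\geq0$, this gives $\lambda(y,t)\geq\nu(t)$. Moreover \eqref{Slow} gives $r(t)^2\geq r^2/2$, so $\D_r\leq4\D_{r(t)}$. By the minimality of $t_1$,
\begin{equation}\label{Past}
\D_r(y,t)\leq4\eps_0e^{-\nu(t)}\qquad\text{for }y\in\overline\B\text{ and }t\in[t_0,t_1)\text{ with }\nu(t)\geq0.
\end{equation}
At time $t_0$ we conclude that
\begin{equation}\label{Start}
\sup_{\overline\B}\D_r(\cdot,t_0)\leq4\eps_0e^{c_0-\beta s}e^{-\lambda_1}\leq\eps_0.
\end{equation}
This is trivial if $t_0=0$, and otherwise follows from \eqref{Past} and \eqref{Constants}. Thus Proposition \ref{Holder} applies.

\subsubsection{The Two Cases}
We show that $\M\leq C_2e^{-\lambda_1}$.

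\textbf{Case 1:} $\lambda_1\geq c_0$. Then $\nu\geq0$ on $[t_0,t_1]$, and \eqref{Past} gives $\M\leq4\eps_0e^{c_0-\lambda_1}$.

\textbf{Case 2:} $\lambda_1<c_0$. The coordinate ball may now leave the region $\{\lambda\geq0\}$. Here we use the first assertion of Proposition \ref{Holder}, which came from the Liouville Theorem. It gives $\M\leq C_1\leq C_1e^{c_0-\lambda_1}$.

In both cases, Proposition \ref{Holder}, \eqref{Start} and \eqref{Constants} yield
\[
\D_r(x,t_1)\leq C_1\big(4\eps_0e^{c_0-\beta s}+C_2\sqrt s\big)e^{-\lambda_1}<\eps_0e^{-\lambda_1}.
\]
This contradicts the choice of $(x,t_1)$. The Claim and Theorem \ref{Criterion} follow. \qed

\section{Flows with Nonnegative Complex Sectional Curvature}\label{SecNonneg}

The condition $\KC\geq0$ means that the complex multilinear extension of the curvature tensor satisfies $\Rm(z,w,\bar z,\bar w)\geq0$ for all complex tangent vectors $z,w$. The sign convention is the one in which real orthonormal pairs give the sectional curvatures. We use the following existence theorem. Its Harnack inequality is inherited from Brendle's \cite{Br} on the closed flows used in the construction.

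\begin{theorem}[{\cite[Theorem 1 and the discussion following it]{CW}}]\label{Existence}
Let $(M,g_0)$ be complete and noncompact with $\KC\geq0$. For some $t_1>0$ there is a complete Ricci flow $g(t)$, $t\in[0,2t_1]$, with $g(0)=g_0$ and $\KC\geq0$, which satisfies
\begin{equation}\label{Harnack}
\partial_tR+\frac Rt+2\langle\nabla R,X\rangle+2\Ric(X,X)\geq0
\end{equation}
for all $t>0$ and all tangent vectors $X$.
\end{theorem}

In the next two subsections $g(t)$ is this flow and $o\in M$ is fixed. Constants may depend on both. Since the sectional curvature is nonnegative, $|\Rm|\leq CR$ and $g(t)$ is nonincreasing in $t$.

\subsection{Growth of the Curvature}

\begin{prop}\label{Quadratic}
For $x\in M$ and $0<t\leq t_1$,
\[
|\Rm|(x,t)\leq\frac Ct\big(1+d_{t_1}(o,x)\big)^2\leq\frac Ct\big(1+d_t(o,x)\big)^2.
\]
\end{prop}

\begin{proof}
Taking $X=0$ in \eqref{Harnack} shows that $tR(x,t)$ is nondecreasing in $t$. It therefore suffices to bound $R(x,t_1)$. Define
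\[
\ell(x)=\inf\int_{t_1}^{2t_1}\big(R(\gamma(t),t)+|\dot\gamma|^2_{g(t)}\big)\,dt
\]
over paths with $\gamma(t_1)=x$ and $\gamma(2t_1)=o$. We have $R\geq0$ and $g(t)\geq g(2t_1)$, and the latter metric is complete. Hence paths of bounded action stay in a compact set. It follows that $\ell$ is continuous and that the infimum is attained by a smooth path $\gamma$. This path solves
\[
\nabla_{\dot\gamma}\dot\gamma=\tfrac12\nabla R+2\Ric(\dot\gamma).
\]
For $e(t)=R+|\dot\gamma|^2$, this equation and \eqref{Harnack} give
\[
e'=\partial_tR+2\langle\nabla R,\dot\gamma\rangle+2\Ric(\dot\gamma,\dot\gamma)\geq-\frac Rt\geq-\frac et.
\]
So $e(t)\geq e(t_1)/2$ on $[t_1,2t_1]$, and
\begin{equation}\label{Action}
R(x,t_1)+|\dot\gamma(t_1)|^2\leq\frac2{t_1}\ell(x).
\end{equation}

Varying the initial point of $\gamma$ gives a smooth function that touches $\ell$ from above at $x$. By the first variation formula, its gradient at $x$ is $-2\dot\gamma(t_1)$, which has norm at most $C\sqrt{\ell(x)}$ by \eqref{Action}. Along any unit speed geodesic of $g(t_1)$, the upper Dini derivative of $\sqrt{1+\ell}$ is thus at most $C$. Hence $\ell(x)\leq C(1+d_{t_1}(o,x))^2$, and \eqref{Action} completes the proof.
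\end{proof}

\subsection{Decay of the Injectivity Radius}
Volume comparison alone loses too many powers of the distance here. Instead we carry a short loop forward in time and then retract it into a fixed compact set.

\begin{prop}\label{Inj}
For $x\in M$ and $0<t\leq t_1$,
\[
\inj_{g(t)}(x)\geq\frac{c\sqrt t}{1+d_t(o,x)}.
\]
\end{prop}

\begin{proof}
On $(M,g(t_1))$, let $b$ be the supremum of the Busemann functions of the rays from $o$. By \cite{CG}, $b$ is convex and $1$-Lipschitz, $b(o)=0$, and the sets $\Omega_a=\{b\leq a\}$ are compact. Choose $R_0\geq1$ with $\Omega_1\subset B_{t_1}(o,R_0)$. Convexity along minimal geodesics from $o$ gives
\[
\Omega_a\subset B_{t_1}(o,aR_0)\qquad(a\geq1).
\]
By \cite{Sha,Yi}, there is a deformation retraction of $\Omega_a$ onto $\Omega_1$ through distance nonincreasing maps $\Omega_a\to\Omega_a$. Let $i_0>0$ be the minimum of $\inj_{g(t_1)}$ on $\Omega_1$.

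Put $a=1+d_t(o,x)$ and $\rho=c\sqrt t/a$. By Proposition \ref{Quadratic}, we can choose $c$, independently of $(x,t)$, so that $\rho\leq\min\{1,i_0\}$ and
\begin{equation}\label{Region}
|\Rm|\leq\rho^{-2}\qquad\text{on }B_{t_1}(o,aR_0+1)\times[t,t_1].
\end{equation}
Suppose that $\inj_{g(t)}(x)<\rho/2$. For $t'\in[t,t_1]$ we have $B_{t'}(x,\rho)\subset B_{t_1}(o,a)$, so \eqref{Region} holds on these balls. By Appendix \ref{AppLoops}, there is a nonconstant $g(t)$-geodesic loop at $x$ of length less than $\rho$.

First keep this loop fixed and move the metric from $g(t)$ to $g(t_1)$. The length does not increase, and the loop lies in $B_{t_1}(o,a)\subset\Omega_a$. Then keep the metric $g(t_1)$ fixed and retract the loop into $\Omega_1$. Again the length does not increase, and the $\rho$-ball about the base point stays in $B_{t_1}(o,aR_0+1)$.

By \eqref{Region}, Lemma \ref{Loops} applies to the combined deformation. It gives a point of $\Omega_1$ with injectivity radius less than $\rho\leq i_0$, a contradiction.
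\end{proof}

\subsection{Strong Uniqueness}

\begin{theorem}\label{Main}
Let $(M^n,g_0)$ be complete with $\KC\geq0$. Any two complete Ricci flows on $M\times[0,T]$ with initial metric $g_0$ are equal, and they have $\KC\geq0$ at every time.
\end{theorem}

\begin{proof}
For closed $M$ this is known \cite{Ha1,BS}, so let $M$ be noncompact. Let $t_0$ be the supremum of the times up to which the two flows agree and have $\KC\geq0$. By continuity, their metrics at time $t_0$ agree and have $\KC\geq0$. This common metric is complete.

Suppose that $t_0<T$, and let $\tg$ be the flow of Theorem \ref{Existence} starting from that metric. By Propositions \ref{Quadratic} and \ref{Inj}, it satisfies \eqref{Hyp} on $(0,t_1]$ with the admissible function $\phi(d)=c/(1+d)$. By Theorem \ref{Criterion}, both flows equal $\tg(t-t_0)$ for $t_0\leq t\leq\min\{T,t_0+t_1\}$. This contradicts the choice of $t_0$.
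\end{proof}

\begin{corollary}\label{Cor}\
\begin{enumerate}
\item A complete three-manifold with nonnegative sectional curvature, or a complete manifold with nonnegative curvature operator, has at most one complete Ricci flow on any interval $[0,T]$.
\item Let $g_0$ be complete with bounded curvature and $\inj_{g_0}(x)\geq\phi(d_{g_0}(o,x))$ for an admissible $\phi$. Then every complete Ricci flow from $g_0$ agrees with Shi's solution for as long as both exist.
\end{enumerate}
\end{corollary}

\begin{proof}
Both conditions in (1) imply $\KC\geq0$, so Theorem \ref{Main} applies.

For (2), let $\tg$ be Shi's solution on an interval $[0,T]$ where $|\tRm|\leq K$. Lengths at any two times differ by at most a factor $\Lambda\geq1$. Put $\rho=\min\{K^{-1/2},\inj_{g_0}(x)\}$. If $\inj_{\tg(t)}(x)<\rho/2\Lambda$, there is a $\tg(t)$-geodesic loop at $x$ whose length is less than $\rho$ at all times. Lemma \ref{Loops} then gives $\inj_{g_0}(x)<\rho$, which is false. Hence \eqref{Hyp} holds with the admissible function $c\,\phi(\Lambda d)$, and Theorem \ref{Criterion} applies.
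\end{proof}

\appendix

\section{Heat Equations on Complete Ricci Flows}\label{AppHeat}

Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow, and let $o\in M$.

\begin{lemma}\label{Distance}\
\begin{enumerate}
\item[(a)] The function $(x,t)\mapsto d_t(o,x)$ is proper and locally Lipschitz.
\item[(b)] If $|\Rm|\leq\rho^{-2}$ on $B_t(o,\rho)$, then $\Box d_t(o,\cdot)\geq-2n/\rho$ where $d_t>\rho$. This holds in the sense of smooth upper barriers whose gradient has unit length at the point of contact.
\item[(c)] If $|\Rm|\leq\rho^{-2}$ on $B_t(o,\rho)\cup B_t(x,\rho)$, then $\partial_td_t(o,x)\geq-4n/\rho$ whenever the derivative exists.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t_k\to t$, then $g(t_k)\to g(t)$ uniformly on the compact set $\overline{B_t(o,L+2)}$. This set therefore contains $B_{t_k}(o,L+1)$ for large $k$, and (a) follows. Parts (b) and (c) are \cite[Lemma 8.3]{Pe}, whose proof uses only the second variation of one minimal geodesic.
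\end{proof}

The next lemma is Chen's localization argument \cite[Section 2]{Ch}.

\begin{lemma}\label{MaxPrinciple}
Let $F$ be smooth on $M\times[s,T]$.
\begin{enumerate}
\item[(a)] If $\Box F\leq C-cF^2$ and $F(\cdot,s)$ is bounded above, then $F$ is bounded above.
\item[(b)] If $F$ is bounded, $\Box F\leq0$ and $F(\cdot,s)\leq0$, then $F\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\rho$ so that Lemma \ref{Distance}(b) applies at all times. Let $\psi\geq0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $L$, the function
\[
\chi=\psi\Big(\frac{d_t(o,\cdot)+2nt/\rho}L\Big)^2
\]
has compact support, and satisfies $\Box\chi\leq C'/L^2$ and $|\nabla\chi|^2\leq C'\chi/L^2$ in the barrier sense.

For (a), at a positive maximum of $\chi F$ with $t>s$,
\[
0\leq\chi\Box F+F\Box\chi+2F\frac{|\nabla\chi|^2}\chi\leq\chi(C-cF^2)+\frac{3C'F}{L^2}.
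\]
Multiplying by $\chi$ bounds $\chi F$ independently of $L$.

For (b), let $\Lambda>\sup|F|$. The function $F-\Lambda(1-\chi)-2\Lambda C't/L^2$ is a strict subsolution. It is nonpositive at $t=s$ and outside the support of $\chi$, hence everywhere. Let $L\to\infty$.
\end{proof}

From now on assume $R\geq-K$, and put $N=R+K+1$. Exhaust $M$ by smooth precompact domains $\Omega_j$, and choose $\zeta_j\in C_c^\infty(\Omega_j)$ with $0\leq\zeta_j\leq1$ and $\zeta_j=1$ on $\Omega_{j-1}$.

Let $h_0\geq0$ be smooth and constant outside a compact set. The Dirichlet solutions $h_j$ of $\Box h_j=0$ on $\Omega_j$ with initial values $\zeta_jh_0$ increase to a bounded solution $h$. It is the only bounded solution with $h(0)=h_0$, by Lemma \ref{MaxPrinciple}(b).

Similarly, for nonzero $w\in C_c^\infty(M)$, the Dirichlet solutions $u_j$ of $\Box^*u_j=0$ with $u_j(T)=w^2$ increase to a solution $u\leq e^{KT}\sup w^2$, which is positive for $t<T$. Each $\int h_ju_j$ is constant in time, so $\int hu$ is constant. Taking $h=1$ shows that $\int u$ is constant.

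\begin{lemma}\label{Duality}
Let $F\geq0$ be smooth.
\begin{enumerate}
\item[(a)] If $\Box F\geq G$ on $M\times[s,T]$ and $Gu$ is integrable there, then
\[
\int Fu\Big|_{t=s}\leq\int Fu\Big|_{t=T}-\int_s^T\!\!\int Gu.
\]
\item[(b)] If $-\Box^*F\leq G$ on $M\times[0,T)$ and $G$ is integrable there, then
\[
\int hF\Big|_{t=T}\leq\int hF\Big|_{t=0}+\int_0^T\!\!\int hG.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The outer normal derivatives of $u_j$ and $h_j$ on $\partial\Omega_j$ are nonpositive. Green's formula gives $\frac d{dt}\int Fu_j\geq\int u_j\Box F$ and $\frac d{dt}\int h_jF\leq-\int h_j\Box^*F$. Integrate in time and let $j\to\infty$.
\end{proof}

Taking $F=N$ and $G=0$ in (a) gives
\begin{equation}\label{NL1}
\sup_t\int Nu<\infty.
\end{equation}

\begin{lemma}\label{HeatBounds}
The function $|\nabla h|$ is bounded. For each $\eps>0$ there is $C_\eps$ such that $|\Delta h|\leq\eps N+C_\eps$.
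\end{lemma}

\begin{proof}
We have $\Box h^2=-2|\nabla h|^2$ and $\Box|\nabla h|^2=-2|\nabla^2h|^2$. For $\Lambda>\sup h$, the function $F=(8\Lambda^2+h^2)|\nabla h|^2$ satisfies
\[
\Box F\leq-2|\nabla h|^4-16\Lambda^2|\nabla^2h|^2+8\Lambda|\nabla^2h||\nabla h|^2\leq-|\nabla h|^4\leq-cF^2.
\]
So $F$ is bounded by Lemma \ref{MaxPrinciple}(a).

Next let $F=\eps N\pm\Delta h-\frac12(1+\eps^{-1})|\nabla h|^2$. Since $\Box\Delta h=2\langle\Ric,\nabla^2h\rangle$,
\[
\Box F\geq\eps|\Ric|^2+|\nabla^2h|^2\geq cF^2-C.
\]
Apply Lemma \ref{MaxPrinciple}(a) to $-F$.
\end{proof}

\section{Lifting Short Loops}\label{AppLoops}

Suppose that $|\Rm|\leq\rho^{-2}$ on a ball $B(p,\rho)$ in a complete manifold. By the Rauch comparison theorem, $\exp_p$ is a local diffeomorphism on the $\rho$-ball in $T_pM$. If moreover $\inj(p)<\rho/2$, Klingenberg's lemma gives a geodesic loop at $p$ of length $2\inj(p)<\rho$. We need the following version of Klingenberg's homotopy argument, in which the metric varies.

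\begin{lemma}\label{Loops}
Let $g_a$, $a\in[0,1]$, be complete metrics depending continuously on $a$ in $C^\infty_{\rm loc}$. Let $\gamma_a$ be a homotopy of rectifiable loops with base points $p_a$. Suppose that $\gamma_a$ has $g_a$-length less than $\rho$, and that $|\Rm(g_a)|\leq\rho^{-2}$ on $B_{g_a}(p_a,\rho)$. If $\gamma_0$ is a nonconstant $g_0$-geodesic loop, then $\inj_{g_1}(p_1)<\rho$.
\end{lemma}

\begin{proof}
By the Gauss lemma, $\gamma_a$ lifts under the exponential map of $g_a$ at $p_a$ to a path that starts at $0$ and stays in the open $\rho$-ball. Since these maps are local diffeomorphisms, the endpoint $v_a$ of the lift depends continuously on $a$. We have $\exp_{p_a}(v_a)=p_a$, and the exponential maps are injective on a uniform neighborhood of $0$. So the set $\{a:v_a=0\}$ is both open and closed.

The lift of $\gamma_0$ is a straight segment, so $v_0\neq0$ and hence $v_1\neq0$. Thus the exponential map of $g_1$ at $p_1$ is not injective on the open $\rho$-ball.
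\end{proof}

\end{document}
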